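\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={16.5cm,22.5cm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\Fo}{\mathsf F}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Cc}{\mathcal C}
\newcommand{\dBL}{\mathrm d_{\mathrm{BL}}}

\title[The sharp threshold for kinetic mean-field limits]{The sharp integrability threshold for\\ kinetic mean-field limits at positive temperature}
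\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove propagation of chaos for second-order particle systems with velocity diffusion and an arbitrary force kernel in $L^p_\loc$, $p>\frac{2d}{d+1}$. No sign, symmetry, potential structure or pointwise bound near the singularities is assumed. In every dimension $d\ge3$, the exponent is sharp: below it, we construct kernels for which the theorem of Bresch, Duerinckx and Jabin fails. For conservative forces in 3D, the method crosses this threshold. It yields the gravitational Vlasov-Poisson-Fokker-Planck equation and, at polynomially vanishing temperature, the Vlasov-Poisson equation of either sign, without cutoff and on arbitrary time intervals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study $N$ identical point particles in $\R^d$, $d\ge2$, coupled through a force kernel $K:\R^d\to\R^d$ in the mean-field scaling. At temperature $\alpha\ge0$, their states $Z_i=(X_i,V_i)\in\D:=\R^d\times\R^d$ solve
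\begin{equation}\label{eq:SDE}
dX_i=V_i\,dt,\qquad dV_i=\Fo_i\,dt+\sqrt{2\alpha}\,dB_i,\qquad \Fo_i:=\frac1{N-1}\sum_{j:j\ne i}K(X_i-X_j),
\end{equation}
with independent Brownian motions $B_i$. The joint density $F_N$ on $\D^N$ obeys the Liouville equation
\begin{equation}\label{eq:Liouville}
\partial_tF_N+\sum_{i=1}^N\big(v_i\cdot\nabla_{x_i}+\Fo_i\cdot\nabla_{v_i}-\alpha\Delta_{v_i}\big)F_N=0,
\end{equation}
and we write $F_{N,n}$ for its marginal on $\D^n$. The initial law $F_N^\circ$ is a symmetric probability density. We assume that there is a probability density $f_\circ$ on $\D$ with
\begin{equation}\label{eq:init}
\limsup_{N\uparrow\infty}\int_{\D^N}\frac{|F_N^\circ|^2}{f_\circ^{\otimes N}}<\infty,\qquad \langle z\rangle^mf_\circ\in L^\infty(\D)\quad\text{for all $m$}.
\end{equation}
The expected limit is the Vlasov equation
\begin{equation}\label{eq:Vlasov}
\partial_tf+v\cdot\nabla_xf+(K\ast f)\cdot\nabla_vf=\alpha\Delta_vf,\qquad f|_{t=0}=f_\circ,
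\end{equation}
where $K\ast f:=K\ast\rho_f$ and $\rho_f:=\int f\,dv$. Chaos propagates on $[0,T]$ if
\begin{equation}\label{eq:chaos}
F_{N,n}(t)\rightharpoonup f(t)^{\otimes n}\quad\text{narrowly, for all $n\ge1$ and $t\in[0,T]$}.
\end{equation}

Bresch, Duerinckx and Jabin~\cite[Theorem~1.1]{BDJ} proved~\eqref{eq:chaos} for every $K\in L^2_\loc$ that is bounded at infinity. Both~\eqref{eq:Liouville} and~\eqref{eq:Vlasov} make sense for $K\in L^1_\loc$, and one would like to know how far the exponent $2$ can be lowered.

\subsection{Main results}
At positive temperature and for $d\ge3$, the answer is
\[p_d:=\frac{2d}{d+1}.\]
We work with the weak duality solutions of~\cite{BDJ}, recalled in Appendix~\ref{app}. Given $K\in L^p_\loc$, we call $F_N$ \emph{approximable} if, along some sequence $\ell\downarrow0$, it is at each time the vague limit of the laws of~\eqref{eq:SDE} with kernels
\begin{equation}\label{eq:approx}
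K_\ell\in C_b^\infty,\qquad K_\ell\to K\ \text{ in }L^p_\loc,\qquad \sup_\ell\sup_{|x|\ge2}|K_\ell(x)|<\infty.
\end{equation}
The family $(K_\ell)_\ell$ is fixed, while the sequence may depend on $N$. Applied to mollifications of $K$, the existence proof in~\cite[Appendix~A]{BDJ} produces such solutions.

\begin{theorem}[Arbitrary interactions above the threshold]\label{th:main}
Let
\[d\ge2,\qquad\alpha>0,\qquad K\in L^p_\loc(\R^d;\R^d)\ \text{ with }\ p>p_d,\qquad\sup_{|x|\ge1}|K(x)|<\infty.\]
Let $F_N$ have initial data satisfying~\eqref{eq:init}, and assume one of the following:
\begin{enumerate}[\rm(i)]
\item $F_N$ is approximable;
\item $K$ is smooth away from the origin, and $F_N$ is any nonnegative weak duality solution.
\end{enumerate}
If $f\in L^\infty(0,T;\mathcal P(\D)\cap L^\infty(\D))$ is a weak solution of~\eqref{eq:Vlasov} with $\rho_f\in L^\infty([0,T]\times\R^d)$, then~\eqref{eq:chaos} holds.
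\end{theorem}

\begin{theorem}[Failure below the threshold]\label{th:sharp}
Let $d\ge3$, and let either $\alpha>0$ and $1\le p<p_d$, or $\alpha=0$ and $1\le p<\frac{2d}{d+2}$. There exist an odd compactly supported kernel $K\in L^p$, smooth away from the origin, a density $f_\circ$ with $\sqrt{f_\circ}\in C_c^\infty(\D)$, and symmetric nonnegative weak duality solutions with $F_N^\circ=f_\circ^{\otimes N}$, such that
\[\liminf_{N\uparrow\infty}\int_{\D}F_{N,1}(t)<1\qquad\text{for every $t>0$}.\]
In particular, \eqref{eq:chaos} fails at every positive time.
\end{theorem}

\begin{remark}\
\begin{enumerate}[(a)]
\item \emph{Assumptions.} Theorem~\ref{th:main} does not need the Fisher-information bound of~\cite{BDJ}. On the other hand, it is stated only on $\R^d$ and for rapidly decaying $f_\circ$, and it requires approximability unless $K$ is smooth away from the origin.

\item \emph{Nature of the failure.} In Theorem~\ref{th:sharp}, the limit equation is not at fault. Since $\|K\ast f\|_{W^{1,\infty}}\le\|K\|_1\|\rho_f\|_{W^{1,\infty}}$, it has a regular local solution by Picard iteration. What happens is that, with probability bounded from below, two particles reach infinite speed within a time $o(1)$. This disproves the extension of~\cite[Theorem~1.1]{BDJ} to $L^1_\loc$ at every temperature. It does not exclude a limit theorem for a dynamics continued by discarding such pairs.

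\item \emph{What is not proved.} The endpoint $p=p_d$ and the optimal exponent in 2D remain open. At $\alpha=0$ we obtain only the negative result: all our convergence proofs use noise.
\end{enumerate}
\end{remark}

\subsection{Extensions and further applications}
In 3D, the Coulomb force just misses $L^{p_3}_\loc=L^{3/2}_\loc$. By Theorem~\ref{th:sharp}, going below this exponent requires some structure. Conservation of energy is enough, whatever the sign.

\begin{theorem}[Conservative interactions in 3D]\label{th:cons}
There is an absolute constant $\iota>0$ such that, for $d=3$ and $K=-\nabla U$ with $U$ even, Theorem~\ref{th:main} holds for all $p\ge\frac32-\iota$. In case~{\rm(i)}, the $K_\ell$ are then required to be gradients of even potentials.
\end{theorem}

This covers $K(x)=\pm x/|x|^3$. For these kernels and smooth data, \eqref{eq:Vlasov} has a global regular solution~\cite{Bou}, so $T$ is arbitrary. We can also let the temperature vanish at a polynomial rate. Write $\mu_N:=\frac1N\sum_i\delta_{Z_i}$, and let $\dBL$ be the bounded-Lipschitz distance.

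\begin{theorem}[The 3D Vlasov-Poisson equation]\label{th:VP}
Let $d=3$, $K(x)=\pm x/|x|^3$, and $\alpha=N^{-c}$ with $0<c\le10^{-4}$. Assume~\eqref{eq:init} with $f_\circ\in C_c^\infty(\D)$, and let $f$ be the global classical solution of~\eqref{eq:Vlasov} without diffusion. For every $T>0$, with probability tending to $1$, the solution of~\eqref{eq:SDE} exists on $[0,T]$ without collision, and
\[\sup_{0\le t\le T}\dBL(\mu_N(t),f(t))\to0\qquad\text{in probability}.\]
\end{theorem}

\subsection{A stopped hierarchy and a Monge-Amp\`ere multiplier}
A force $N^{-1}|x|^{-\gamma}$ changes velocities by order one at distance $r=N^{-1/(\gamma-1)}$. About $N^2r^{d-1}$ such encounters occur per unit time. This number vanishes precisely when $\gamma<\frac{d+1}2=d/p_d$, which explains the threshold.

Our starting point is the $L^q$ estimate on the BBGKY hierarchy due to Bresch, Jabin and Soler~\cite{BJS}; see also~\cite{Lacker}. Forces among tagged particles are divergence-free and drop out, while diffusion absorbs the forces due to the other particles. The difficulty is to integrate over the velocities of the latter. In~\cite{BJS}, this is done with a Gibbs weight, which requires a repulsive potential. We instead stop the dynamics when impulses become large. For every $p>1$, it turns out that chaos can only break down if a single pair exchanges an impulse as large as a power of $N$.

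To exclude this event, we use a Morawetz identity, as Nam and Nguyen~\cite{NN} did for power singularities following~\cite{LP}. If $(y,u)$ is the relative state of a pair and $\psi$ is convex and $1$-Lipschitz, then $\int D^2\psi(y)(u,u)\,dt$ is controlled by the impulses received, however the trajectory is bent. A radial $\psi$ cannot see the singularities of a general kernel. We therefore choose $\psi$ so that $\det D^2\psi\gtrsim|K|^p$ near the singularities. This use of a Brenier potential is borrowed from Serre's compensated integrability~\cite{Serre}, and it produces exactly the exponent $p_d$.

The counterexample rests on a self-similar spiral orbit that falls into the origin. We prescribe the spectrum of its linearization, so that it attracts an open set of incoming trajectories.

\subsection{Comparison with previous results}
\subsubsection{Kernels without structure}
Bounded forces were treated in~\cite{JW}, and square-integrable forces in~\cite{BDJ}. Duerinckx and Jabin~\cite{DJ} reached $p>\frac{6d}{3d+1}$ for $\alpha>0$, and indicate a refinement that stays above $\frac{4d}{2d+1}$. In 3D, Theorem~\ref{th:main} thus lowers the proved exponent from $\frac95$ to $\frac32$. Nam and Nguyen~\cite{NN} treat odd kernels with $|K(x)|\le C|x|^{-\gamma}$, $\gamma<\frac{d+1}2$. This is the same scaling as ours, but their proof uses the pointwise bound. Their result is stated for $\alpha=N^{-c}$ with $\frac12<c<1$, and they note that it extends to larger temperatures. We know of no earlier counterexample in this range.

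\subsubsection{Coulomb interactions with diffusion}
Repulsive forces at fixed temperature, including the 3D Coulomb force, are covered by~\cite{BJS,FW,JiWu}. The attractive case is treated in 2D in~\cite{DJ,NN}. To our knowledge, the attractive 3D case is new, and so is Theorem~\ref{th:VP} for both signs. The noise in that theorem is much stronger than in~\cite{NN}.

\subsubsection{Deterministic dynamics}
For $\alpha=0$, see~\cite{HJ,BDJ,DJ}, the preprint~\cite{ALF} on sub-Coulomb power singularities, and~\cite{LaPi} for Coulomb forces with a cutoff. He and Lin~\cite{HL} and the companion paper~\cite{HL2} derive the 3D Vlasov-Poisson equation with neither noise nor cutoff, on a time interval limited by the size of the data. Theorem~\ref{th:VP} has no such time restriction, but it needs noise.

\subsection{Organization of the paper}
Section~\ref{sec:hier} bounds the stopped marginals, and Section~\ref{sec:pair} bounds the impulse exchanged by a pair. Theorems~\ref{th:main}, \ref{th:cons} and~\ref{th:VP} are proved in Section~\ref{sec:limit}, and Theorem~\ref{th:sharp} in Section~\ref{sec:sharp}. Appendix~\ref{app} connects the particle estimates with weak duality solutions. Throughout, $q'$ is the conjugate exponent of $q$, $\mathsf B_L$ is the centered ball of radius $L$, $X_{ij}:=X_i-X_j$, $V_{ij}:=V_i-V_j$, and $N$ is large.

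\section{Stopped marginals}\label{sec:hier}
In Sections~\ref{sec:hier} and~\ref{sec:pair}, the kernel in~\eqref{eq:SDE} belongs to $C_b^\infty$ and may depend on $N$. The initial law is $f_\circ^{\otimes N}$, and $\alpha>0$. We split the force as
\begin{equation}\label{eq:split}
\Fo_i=E_0(t,X_i)+\beta_i+\frac1{N-1}\sum_{j:j\ne i}H(X_{ij}),
\end{equation}
where $E_0,H\in C_b^\infty$ are deterministic and $\beta_i$ is the remainder. For $i\le n$, let
\[S_i^n[g]:=\frac1{N-1}\sum_{j>n}g(X_{ij}),\]
and let $S_i[g]$ be the same sum over all $j\ne i$. With $h:=|H|$, the \emph{impulses} are
\[Y_{ij}(t):=\frac1{N-1}\int_0^th(X_{ij})\,ds,\qquad A_i:=\sum_{j:j\ne i}Y_{ij}.\]

Let $\tau\le T$ be a stopping time, invariant under relabelling, before which the particles stay in a deterministic bounded set. For a random variable $\Xi\ge0$, define the density $G_t^n[\Xi]$ by
\[\int_{\D^n}\varphi\,G_t^n[\Xi]=\E\big[\one_{t<\tau}\,\Xi\,\varphi(Z_1(t),\ldots,Z_n(t))\big].\]
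The $N$-particle density is at most $\|f_\circ\|_\infty^N$. Hence $G_t^n[\Xi]$ is bounded and compactly supported whenever $\Xi$ is bounded on $\{t<\tau\}$. H\"older's inequality in the last variable gives, for $i\le n$ and $g\ge0$,
\begin{equation}\label{eq:Holder}
\big\|G_t^n[\Xi\,g(X_{i,n+1},V_{n+1})]\big\|_q\le\|g\|_{q'}\|G_t^{n+1}[\Xi]\|_q.
\end{equation}
The next lemma is a version of the estimate of~\cite{BJS} that allows stopping and path-dependent weights.

\begin{lemma}\label{lem:dual}
Let $2\le q<\infty$. Let $W\ge0$ be adapted, with $dW=\zeta\,dt+\sqrt{2\alpha}\sum_{i\le n}\xi_i\cdot dB_i$, where $W,\zeta,\xi_i$ are bounded before $\tau$. Then, with $e_i:=\beta_i+S_i^n[H]$,
\[\|G_t^n[W]\|_q\le\|G_0^n[W]\|_q+\int_0^t\|G_s^n[\zeta_+]\|_q\,ds+\bigg(\frac q\alpha\sum_{i=1}^n\int_0^t\big\|G_s^n[|We_i+2\alpha\xi_i|]\big\|_q^2\,ds\bigg)^{\frac12}.\]
\end{lemma}

\begin{proof}
Take $0\le\varphi\in C_c^\infty(\D^n)$ with $\|\varphi\|_{q'}=1$. Let $\phi\ge0$ solve the backward Kolmogorov equation with $\phi(t)=\varphi$, for $n$ particles driven only by $E_0$, their mutual forces $H/(N-1)$, and the noise. This drift is smooth and divergence-free. Multiplying the equation by $\phi^{q'-1}$ therefore gives
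\begin{equation}\label{eq:energy}
\|\phi(s)\|_{q'}\le1,\qquad\sum_{i=1}^n\int_0^t\!\int\phi^{q'-2}|\nabla_{v_i}\phi|^2\le\frac1{\alpha q'(q'-1)}\le\frac q\alpha.
\end{equation}
Apply It\^o's formula to $\one_{\tau>0}W\phi(s,Z_1,\ldots,Z_n)$ up to time $t\wedge\tau$. Dropping the nonnegative terminal contribution of $\{\tau\le t\}$, we find
\[\int\varphi\,G_t^n[W]\le\int\phi(0)\,G_0^n[W]+\int_0^t\!\int\Big(\phi\,G_s^n[\zeta_+]+\sum_{i=1}^nJ_i|\nabla_{v_i}\phi|\Big),\]
where $J_i:=G_s^n[|We_i+2\alpha\xi_i|]$. By H\"older's inequality, $\int J_i^2\phi^{2-q'}\le\|J_i\|_q^2$. The claim follows from the Cauchy-Schwarz inequality and~\eqref{eq:energy}.
\end{proof}

The resulting hierarchy is solved as follows. Suppose that bounded functions $u_n\ge0$ on $[0,T]$ satisfy $u_{N+1}=0$ and
\begin{equation}\label{eq:ODE}
u_n(t)\le3L^n+n\int_0^t(Du_n+D'u_{n+1}),\qquad D'Le^{2DT}\le D.
\end{equation}
Then $u_n(t)\le3L^ne^{2Dnt}$, by Gr\"onwall's lemma and downward induction on $n$.

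We now fix the setting for the convergence proofs. Let $1<p\le2$, $0<b\le\frac{p-1}2$ and $0<\e\le\frac{b^2}{100d}$, and set
\[a:=b/8,\qquad R:=N^\e,\qquad R_0:=R^{1/100}.\]
The temperature, an exponent $q$, the splitting~\eqref{eq:split}, and a symmetric stopping time $\tau_0\le T$ may all depend on $N$. With $\sigma:=\sqrt{\alpha/q}$, we assume for some constants $C_*\ge1$ and $\eta>0$ that
\begin{equation}\label{eq:setting}
\begin{gathered}
\tfrac{2p}{p-1}\le q\le\log N,\qquad R^{-1}\le\alpha\le C_*/q,\qquad|E_0|\le C_*,\qquad\max_i|\beta_i|\le C_*\sigma\ \text{ on }[0,\tau_0),\\
\operatorname{supp}H\subset\mathsf B_3,\qquad\|h\|_p\le1,\qquad\|h\|_{q'}\le\eta\sigma.
\end{gathered}
\end{equation}
In this section, constants $C$ depend only on $d,T,f_\circ,C_*$. Note that $\sigma\le C$, $\alpha\le C\sigma$ and $R^{-1}=o(\sigma)$.

Set $w_i(t):=V_i(0)+\sqrt{2\alpha}B_i(t)$. Let $\tau$ be the minimum of $\tau_0$ and the first time at which one of the following holds:
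\begin{enumerate}[\quad(S1)]
\item $\max_i(|X_i(0)|+|w_i|)\ge R_0$;
\item $\#\{i:A_i\ge1\}\ge N^{1-2a}$;
\item $\max_iA_i\ge R$;
\item $\max_{i\ne j}Y_{ij}\ge R^{3/4}$.
\end{enumerate}
Before $\tau$, we have $|V_i-w_i|\le C+A_i$ and $|Z_i|\le CR$. We use the weights
\[\omega_i:=e^{C_1(T-t)}\langle w_i\rangle^{d+1}\ge1,\qquad W_n:=\exp\Big(R^{-3/4}\sum_{j>n}Y_{1j}\Big)\prod_{i=1}^n\omega_i,\]
where $C_1$ is large enough that $\omega_i$ has nonpositive drift. By~(S4), $W_n\omega_{n+1}\le eW_{n+1}$ before $\tau$.

\begin{lemma}\label{lem:hier}
There are $\eta_0,\Lambda>0$, depending only on $d,T,f_\circ,C_*$, such that for $\eta\le\eta_0$,
\[\|G_t^n[W_n]\|_q\le\Lambda^n,\qquad 1\le n\le N,\quad0\le t\le T.\]
\end{lemma}

\begin{proof}
Call $g\ge0$ \emph{admissible} if $\|g\one_{g>N^a}\|_p\le1$. Since $p/q'\ge1+b$, such a function satisfies
\begin{equation}\label{eq:tail}
\|g\one_{g>L}\|_{q'}\le L^{-b}\qquad\text{for $L\ge N^a$}.
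\end{equation}
By~(S2), the particles with $A_j\ge1$ contribute at most $2N^{-a}\le R^{-1}$ to $S_i^n[g\one_{g\le N^a}]$. All other particles satisfy $\langle V_j\rangle^{d+1}\le C\omega_j$. Hence, before $\tau$,
\begin{equation}\label{eq:gtilde}
S_i^n[g]\le\frac1R+\frac1{N-1}\sum_{j>n}\tilde g(X_{ij},V_j)\,\omega_j,\qquad
\tilde g(x,v):=g(x)\Big(\frac{C}{\langle v\rangle^{d+1}}+\one_{g(x)>N^a}\one_{|v|\le CR}\Big).
\end{equation}
By~\eqref{eq:tail} and $ab\ge(d+1)\e$, we have $\|\tilde g\|_{q'}\le C(\|g\|_{q'}+R^{-1})$. For $g=h$, exchangeability and~\eqref{eq:Holder} then give
\[\big\|G^n[W_nS_i^n[h]]\big\|_q\le\sigma\|G^n[W_n]\|_q+C\eta\sigma\|G^{n+1}[W_{n+1}]\|_q.\]
In Lemma~\ref{lem:dual} with $W=W_n$, we have $\zeta\le W_nS_1^n[h]$ and $|We_i+2\alpha\xi_i|\le W_n(C\sigma+S_i^n[h])$. Thus $u_n:=\|G^n[W_n]\|_q^2$ satisfies the first inequality in~\eqref{eq:ODE} with $L=C$, $D=C$ and $D'=C\eta^2$. The second one holds for small $\eta$.
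\end{proof}

From now on $\eta\le\eta_0$. We write $O(N^{-\infty})$ for a quantity that decays faster than any power of $N$.

\begin{lemma}\label{lem:moment}
Let $g$ be admissible, let $t\le T$, and set $\Theta:=C(\|g\|_{q'}+R^{-1})$ with $C$ large enough. If $g\le\sqrt N$, then, uniformly in $t$ and $x$,
\begin{equation}\label{eq:moment}
\Pm\big[t<\tau,\ S_1[g]>\Theta\big]+\Pm\big[t<\tau,\ g\ast\mu_N(x)>\Theta\big]=O(N^{-\infty}).
\end{equation}
Without this restriction,
\begin{equation}\label{eq:excess}
\E\big[\one_{t<\tau}(S_1[g]-\Theta)_+\big]\le N^{-b/3}.
\end{equation}
\end{lemma}

\begin{proof}
If $g\le\sqrt N$, the terms $s_j:=\tilde g(X_{1j},V_j)\omega_j/(N-1)$ are at most $N^{-1/3}$ before $\tau$. For $m:=\lceil\log^2N\rceil$, this gives
\begin{equation}\label{eq:factorial}
\Big(\sum_js_j-m\max_js_j\Big)_+^m\le\sum_{j_1,\ldots,j_m\text{ distinct}}s_{j_1}\cdots s_{j_m},\qquad m\max_js_j\le R^{-1}.
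\end{equation}
By Lemma~\ref{lem:hier}, the expectation of this sum on $\{t<\tau\}$ is at most $CR^{2d}(\Lambda\|\tilde g\|_{q'})^m$. Markov's inequality and~\eqref{eq:gtilde} bound the first probability by $CR^{2d}2^{-m}$. The second is treated in the same way, with $x$ in place of $X_1$. For~\eqref{eq:excess}, apply this to $g\one_{g\le\sqrt N}$, and note that~\eqref{eq:tail} gives $\E[\one_{t<\tau}S_1[g\one_{g>\sqrt N}]]\le CR^{3d}N^{-b/2}$.
\end{proof}

\begin{lemma}\label{lem:stops}
For $\eta_0$ small enough, the probability that one of {\rm(S1)--(S3)} holds at time $\tau$ tends to $0$.
\end{lemma}

\begin{proof}
For~(S1), use the decay of $f_\circ$ and Gaussian tails. For~(S2), take $g=h$ in~\eqref{eq:excess}. If $\eta_0$ is small, then $T\Theta\le\frac12$, so that $\Pm[A_1(\tau)\ge1]\le2TN^{-b/3}$. We conclude by Markov's inequality, as $2a<b/3$. Finally, Lemma~\ref{lem:hier} gives
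\[\E\exp\big(R^{-3/4}A_1(\tau)\big)\le1+e\int_0^T\E\big[\one_{t<\tau}W_2\,h(X_{12})\big]dt\le CR^{3d},\]
so~(S3) has probability at most $CNR^{3d}\exp(-R^{1/4})$.
\end{proof}

\section{Impulse exchanged by a pair}\label{sec:pair}
So far, any $p>1$ was allowed. The threshold enters only through~(S4).

\begin{lemma}\label{lem:MA}
There is a smooth convex function $\psi$ on $\R^d$ with $|\nabla\psi|\le1$ and $\det D^2\psi\ge c_dh^p$.
\end{lemma}

\begin{proof}
Let $g:=h^p+\chi_0$, where $0\le\chi_0\in C_c(\R^d)$ is fixed and equals $1$ on $\mathsf B_3$. By Brenier's theorem~\cite{Bre}, the gradient of a convex function $\psi_0$ pushes $g/\int g$ onto the uniform law on $\mathsf B_1$. We may take $\psi_0$ to be $1$-Lipschitz on $\R^d$. By~\cite[Theorem~4.4]{McC}, the absolutely continuous part of $D^2\psi_0$ has determinant $|\mathsf B_1|g/\int g$ almost everywhere on $\{g>0\}$. The singular part is nonnegative. Since $\det^{1/d}$ is concave and monotone on nonnegative matrices, every mollifier $\vartheta$ satisfies
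\[\big(\det D^2(\vartheta\ast\psi_0)\big)^{1/d}\ge c\,\vartheta\ast g^{1/d}.\]
As $g$ is continuous and $g\ge1$ on $\mathsf B_3$, a sufficiently narrow mollifier gives the claim.
\end{proof}

\begin{proposition}\label{prop:pair}
Assume~\eqref{eq:setting} with $\eta\le\eta_0$, and one of the following:
\begin{enumerate}[\rm(a)]
\item $p>p_d$, with $\e$ small and $q$ large enough, depending only on $d,p$;
\item $d=3$, $b=\frac15$, $\e=10^{-4}$, $\frac32-\iota\le p\le\frac32$ and $q\ge2+2/\iota$, where $\iota>0$ is a small absolute constant, and there is an even smooth function $\Psi$ with
\[\|H+\nabla\Psi\|_\infty+\|\Psi\|_{p^*}=O(1),\qquad p^*:=\tfrac{3p}{3-p}.\]
\end{enumerate}
Then $\Pm[\tau<\tau_0]\to0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:stops}, it remains to exclude~(S4).

\medskip\noindent\emph{Step 1: Morawetz identity.}
For $(y,u):=(X_{ij},V_{ij})$, It\^o's formula reads
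\begin{equation}\label{eq:Morawetz}
\int_0^\tau D^2\psi(y)(u,u)\,dt=\big[u\cdot\nabla\psi(y)\big]_0^\tau-\int_0^\tau\nabla\psi(y)\cdot\big((\Fo_i-\Fo_j)\,dt+\sqrt{2\alpha}\,d(B_i-B_j)\big).
\end{equation}
The martingale has quadratic variation at most $C$. By~(S3), with probability tending to $1$, the right-hand side is thus at most $CR$ for all pairs. Define
\[\Gamma:=NR^{-1/2},\qquad h_*(y,u):=h(y)\,\one_{h(y)>\Gamma(1+D^2\psi(y)(u,u))},\qquad\Sigma:=\frac1{N-1}\sum_{i\ne j}\int_0^\tau h_*(X_{ij},V_{ij})\,dt.\]
On that event, $Y_{ij}(\tau)\le CR^{1/2}+\Sigma$. It therefore suffices to prove that $R^{-3/4}\Sigma\to0$ in probability.

For fixed $y$, the set $\{u:h_*(y,u)>0\}$ lies in an ellipsoid. By Lemma~\ref{lem:MA}, its volume is at most $C(h(y)^{1-p/d}/\Gamma)^{d/2}$. Taking a geometric mean with the volume of $\mathsf B_L$, we get for $s\ge1$,
\begin{equation}\label{eq:ellipsoid}
\int_{|u|\le L}h_*(y,u)^s\,du\le CL^{d-2}\,\Gamma^{-1}h(y)^{s+1-p/d}\,\one_{h(y)>\Gamma}.
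\end{equation}

\medskip\noindent\emph{Step 2: Case {\rm(a)}.}
Write $p(1+\frac1d)=2+3\delta$ with $\delta>0$, and let $q'\le1+\delta$. Integrating~\eqref{eq:ellipsoid} with $s=q'$ and using $\|h\|_p\le1$, we find
\[\|h_*\one_{|u|\le CR}\|_{q'}\le CR^d\,\Gamma^{1-(2+3\delta)/q'}\le CR^d\,\Gamma^{-1-\frac\delta{1+\delta}}.\]
Lemma~\ref{lem:hier} then yields $\E\Sigma\le CNR^{3d}\Gamma^{-1-\delta/(1+\delta)}$, which tends to $0$ if $\e$ is small.

\medskip\noindent\emph{Step 3: Case {\rm(b)}, pairs disturbed by a third particle.}
Let $s:=1+\iota$, so that $q\ge2s'$. The densities $G^n_t[1]$ have mass at most one, so they are bounded in $L^{s'}$ for $n\le3$. Use~\eqref{eq:ellipsoid} where $h\le N^2$, and $h_*\le h$ elsewhere. For $L\ge1$, this gives
\begin{equation}\label{eq:critical}
\|h_*\one_{|u|\le L}\|_s\le C\big(L\,\Gamma^{-1}N^{2(s+1-4p/3)}+L^3N^{2(s-p)}\big)^{1/s}\le CL^3R^{1/2}N^{-1+O(\iota)}.
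\end{equation}
Here and below, $O(\iota)$ has an absolute implicit constant.

Let $h^\sharp:=h\one_{h>\sqrt N}$ and $I(t):=\int_0^t(S_1^2[h^\sharp]+S_2^2[h^\sharp])$. Define $I_{ij}$ in the same way for every pair. By~\eqref{eq:moment}, the event
\[\mathcal N_t:=\{t<\tau,\ \max_iS_i[h-h^\sharp]>C\sigma\}\]
has probability $O(N^{-\infty})$. Interpolation between $L^1$ and $L^q$ gives $\|G_t^2[\one_{\mathcal N_t}]\|_{s'}=O(N^{-\infty})$. For $n=2$ and $t<\tau$, we have
\begin{equation}\label{eq:ext}
|e_1|+|e_2|\le C\sigma+2\sqrt N\one_{\mathcal N_t}+\dot I,\qquad I\le2R.
\end{equation}
Moreover, $\|G_t^2[\dot I]\|_{s'}\le CR^3N^{-1/10}$, by~\eqref{eq:Holder} and $\|h^\sharp\|_s\le N^{-1/10}$. Apply Lemma~\ref{lem:dual} with $W=I$ and exponent $s'$. Since $\sqrt{s'/\alpha}\le\sigma^{-1}\le R$, Gr\"onwall's lemma yields
\[\|G_t^2[I]\|_{s'}\le CR^5N^{-1/10}.\]
Let $\Sigma_1$ be the part of $\Sigma$ coming from the times at which $I_{ij}>R^{-1}$. By~\eqref{eq:critical} with $L=CR$,
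\[\E\Sigma_1\le CN\cdot R\cdot R^5N^{-1/10}\cdot R^6\cdot R^{7/2}N^{-1+O(\iota)}\to0.\]

\medskip\noindent\emph{Step 4: Case {\rm(b)}, undisturbed pairs.}
Since $p^*=3+O(\iota)$, we have
\[\E\sum_{i\ne j}\int_0^\tau\Big(\frac{|\Psi|}N\one_{|\Psi|>N}\Big)(X_{ij})\,dt\le CN^2R^9N^{-p^*/s}\to0.\]
Similarly, $\Pm[\max_{i\ne j}|\Psi(X_{ij}(0))|>N]\le CN^{2-p^*}\to0$. With probability tending to $1$, we thus have for all pairs
\[|\Psi(X_{ij}(0))|\le N,\qquad\int_0^\tau|\Psi(X_{ij})|\,dt\le CN,\qquad\int_0^\tau\sqrt N\one_{\mathcal N_t}\,dt\le R^{-1}.\]
We work on this event, with $\tau>0$. The relative energy $\mathcal H:=\frac14|u|^2+\frac{\Psi(y)}{N-1}$ of the pair $(1,2)$ satisfies
\[d\mathcal H=\big(\tfrac12u\cdot(e_1-e_2+O(1))+3\alpha\big)dt+d\mathcal M,\qquad d\langle\mathcal M\rangle=\alpha|u|^2dt,\qquad|\mathcal H(0)|\le R_0^2+2.\]
Suppose that $|\mathcal H|$ first reaches $R_0^3$ at a time $t\le\tau$ with $I(t)\le R^{-1}$. Then $\int_0^t|u|^2\le CR_0^3$. By~\eqref{eq:ext} and $|u|\le CR$, the drift has contributed at most $CR_0^{3/2}$. Hence $|\mathcal M_t|\ge\frac12R_0^3$ while $\langle\mathcal M\rangle_t\le CR_0^3$, which has probability $O(N^{-\infty})$. Moreover, as $\Psi$ is even, \eqref{eq:ext} gives $|Z_1+Z_2|\le CR_0$ as long as $I\le R^{-1}$.

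With probability tending to $1$, we therefore have $\Sigma\le\Sigma_1+\Sigma_2$, where $\Sigma_2$ is the part of $\Sigma$ in which $(Z_i,Z_j)$ lies in
\[\mathcal D:=\{|\mathcal H|\le R_0^3,\ |z_1+z_2|\le CR_0\}.\]
Where $|\Psi(y)|\le2NR_0^3$, we have $|u|\le CR_0^{3/2}$ on $\mathcal D$, and we use~\eqref{eq:critical}. Elsewhere, $u$ lies in a shell of volume at most $CR_0^3(|\Psi(y)|/N)^{1/2}$, and H\"older's inequality gives
\[\int h^s\Big(\frac{|\Psi|}N\Big)^{\frac12}\one_{|\Psi|>N}\le\bigg(\int\Big(\frac{|\Psi|}N\Big)^{p^*}\bigg)^{1-s/p}\le CN^{-1+O(\iota)}.\]
Altogether, $\E\Sigma_2\le CN\|h_*\one_{\mathcal D}\|_s\le CR_0^{11}R^{1/2}N^{O(\iota)}$. This is $o(R^{3/4})$ for small $\iota$.
\end{proof}

\section{Mean-field limits}\label{sec:limit}
Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $\mathsf B_2$ and supported in $\mathsf B_3$. Let $P_t$ be the semigroup generated by $v\cdot\nabla_x+\alpha\Delta_v$. At fixed $\alpha>0$, differentiating its Gaussian kernel gives
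\begin{equation}\label{eq:Kolm}
\|\nabla_vP_t\varphi\|_s\le Ct^{-1/2}\|\varphi\|_s,\qquad1\le s\le\infty.
\end{equation}

\subsection{Fixed temperature}
\begin{proposition}\label{prop:limit}
Let $\alpha,K,f$ and the initial data be as in Theorem~\ref{th:main} or~\ref{th:cons}. Consider~\eqref{eq:SDE} with kernels $K_N:=K_{\ell_N}$ from~\eqref{eq:approx} such that $\|K_N-K\|_{L^1\cap L^p(\mathsf B_N)}\to0$. Then
\[\Pm\Big[\max_i\sup_{[0,T]}|Z_i|>N\Big]\to0,\qquad\sup_{[0,T]}\dBL(\mu_N,f)\to0\quad\text{in probability}.\]
\end{proposition}

\begin{proof}
By~\eqref{eq:init} and the Cauchy-Schwarz inequality, we may assume $F_N^\circ=f_\circ^{\otimes N}$.

\medskip\noindent\emph{Step 1: Splitting of the force.}
Lowering $p$ if necessary, fix $b,\e,q$ as required in~\eqref{eq:setting} and Proposition~\ref{prop:pair}. Set $M:=1+(1+\|K\|_{L^1(\mathsf B_3)})\|\rho_f\|_\infty$. Given $K^c\in C_c^\infty(\mathsf B_3)$, define
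\[E_0:=0,\qquad H:=\chi K_N-K^c,\qquad\tau_0:=T\wedge\inf\{t:\||K^c|\ast\mu_N(t)\|_\infty\ge M\}.\]
Before $\tau_0$, we have $|\beta_i|\le\sup_{|x|\ge2}|K_N|+2M$. This fixes $C_*$, and hence $\eta_0$, \emph{independently of $K^c$}. Now choose $K^c$ so close to $\chi K$ in $L^p$ that~\eqref{eq:setting} holds with $\eta=\eta_0$, and that
\begin{equation}\label{eq:margin}
\||K^c|\ast f\|_\infty\le M-1.
\end{equation}
In the conservative case, write $K_N=-\nabla U_N$, where $U_N$ has mean zero on $\mathsf B_3$. By the Poincar\'e-Sobolev inequality, $U_N$ is bounded in $L^{p^*}(\mathsf B_3)$. It is uniformly Lipschitz on $\mathsf B_3\setminus\mathsf B_2$, hence uniformly bounded there. So $\Psi:=\chi U_N$ satisfies assumption~(b). In both cases, $\Pm[\tau<\tau_0]\to0$.

\medskip\noindent\emph{Step 2: Compactness.}
By density and Lusin's theorem, there are bounded continuous kernels $K^{(m)}$ with $\|K-K^{(m)}\|_{L^1\cap L^p(\R^d)}\le\frac1m$. For $m\ge2$, estimate~\eqref{eq:excess} with $g=|K_N-K^{(m)}|\one_{\mathsf B_N}$ gives
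\begin{equation}\label{eq:force}
\int_0^\tau\frac1N\sum_i\Big(|\Fo_i-K^{(m)}\ast\mu_N(X_i)|-\frac Cm\Big)_+dt\to0
\end{equation}
in mean, with $C$ independent of $m$. For $\varphi\in C_c^2(\D)$, the martingale part of $\int\varphi\,d\mu_N$ has quadratic variation $O(N^{-1})$.

Put all the systems on one probability space. Every subsequence has a further subsequence along which the following hold almost surely: $\mu_N(0)\rightharpoonup f_\circ$; \eqref{eq:force} holds for all $m$; and the martingales tend to $0$ uniformly in time for a countable dense set of $\varphi$. Fix such an outcome. By~\eqref{eq:force} with $m=2$ and the Arzel\`a-Ascoli theorem, we can extract again so that $\tau\to\bar\tau$ and $\mu_N(\cdot\wedge\tau)\to\mu$ vaguely, uniformly in time. On $[0,\bar\tau]$, the limit solves
\[\partial_t\mu+v\cdot\nabla_x\mu+\operatorname{div}_v(\bar\Fo\mu)=\alpha\Delta_v\mu\]
with a bounded field $\bar\Fo$. Hence, for $\varphi\in C_c^\infty(\D)$,
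\begin{equation}\label{eq:Duhamel}
\int\varphi\,d\mu_t=\int(P_t\varphi)f_\circ+\int_0^t\!\int\nabla_vP_{t-s}\varphi\cdot\bar\Fo\,d\mu_s\,ds.
\end{equation}
Letting $\varphi\uparrow1$ shows that $\mu_t$ has mass one, so the convergence is narrow. Then~\eqref{eq:force} implies that $|\bar\Fo-K^{(m)}\ast\mu|\le C/m$ holds $\mu_t\,dt$-almost everywhere.

\medskip\noindent\emph{Step 3: Identification of the limit.}
The solution $f$ satisfies~\eqref{eq:Duhamel} with the bounded field $K\ast f$. In total variation norm,
\[\|\bar\Fo\mu-(K\ast f)f\|\le C\|\mu-f\|+\int|\bar\Fo-K\ast f|\,d(\mu\wedge f)\le C\|\mu-f\|+\frac Cm+\int|K^{(m)}\ast(\mu-f)|\,\rho_f.\]
As $\rho_f$ is bounded, the last integral is at most $C\|\mu-f\|$, uniformly in $m$. Letting $m\uparrow\infty$ and using~\eqref{eq:Kolm}, we obtain
\[\|\mu_t-f(t)\|\le C\int_0^t(t-s)^{-1/2}\|\mu_s-f(s)\|\,ds.\]
Hence $\mu=f$ on $[0,\bar\tau]$. This proves that $\sup_{[0,\tau]}\dBL(\mu_N,f)\to0$ in probability. By~\eqref{eq:margin}, with probability tending to $1$ we have $\||K^c|\ast\mu_N(\tau)\|_\infty<M$, and thus $\tau=\tau_0=T$.
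\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:cons}]
Fix $t$, $n$ and $0\le\varphi\in C_c(\D^n)$. Let $\chi_N\in C_c(\D^N;[0,1])$ equal $1$ on $\{\max_i|z_i|\le N\}$. In case~(i), choose $\ell_N$ so small that Proposition~\ref{prop:limit} applies and that the corresponding particle system satisfies
\[\int\varphi\chi_NF_N(t)=\E[\varphi\chi_N(Z(t))]+o(1).\]
In case~(ii), the same is possible by Lemma~\ref{lem:compare}. By exchangeability and Proposition~\ref{prop:limit}, the right-hand side tends to $\int\varphi f(t)^{\otimes n}$. Thus $\liminf_N\int\varphi F_{N,n}(t)\ge\int\varphi f(t)^{\otimes n}$. Since $F_{N,n}(t)$ has mass at most one, this implies~\eqref{eq:chaos}.
\end{proof}

\subsection{Vanishing temperature}
We now replace the compactness argument by a comparison of trajectories. The second-order Gr\"onwall estimate below is in the spirit of~\cite{LaPi}.

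\begin{proof}[Proof of Theorem~\ref{th:VP}]
We may again assume $F_N^\circ=f_\circ^{\otimes N}$. For both signs, $f$ is smooth and compactly supported on $[0,T]$; see~\cite{Pf}. Write $K=-\nabla U$ with $U=\pm1/|x|$, and set $K_\ell:=-\nabla\big((1-\chi(3x/\ell))U\big)$. By Lemma~\ref{lem:compare}(i), it suffices to treat~\eqref{eq:SDE} with kernel $K_{\ell_N}$, for an arbitrary sequence $\ell_N\le\alpha$, and to check in addition that the particles stay in $\{|z|\le N\}$.

Take $b,\e$ as in Proposition~\ref{prop:pair}(b), $p=\frac32-\iota$, $q=\log N$, and
\[E_0:=K\ast f,\qquad H:=K_{\ell_N}-K_\alpha,\qquad\tau_0:=T\wedge\inf\{t:\max_i|\beta_i|\ge\alpha^{3/4}\}.\]
Here $\beta_i=\frac N{N-1}K_\alpha\ast\mu_N(X_i)-E_0(X_i)$. Since $h\le C|x|^{-2}\one_{\mathsf B_\alpha}$, we have $\|h\|_p\to0$ and $\|h\|_{q'}\le C\alpha=o(\sigma)$. Also $\alpha^{3/4}=o(\sigma)$. So~\eqref{eq:setting} holds, and $\Pm[\tau<\tau_0]\to0$.

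Let $\bar Z_i$ have the same initial state and noise as $Z_i$, but feel only the force $E_0$. Let $\bar\mu_N$ be the empirical measure of these independent particles, and $\bar f$ their common density. The difference $\bar f-f$ solves a linear kinetic equation with source $\alpha\Delta_vf$. The maximum principle gives $|\bar f-f|\le C\alpha\langle z\rangle^{-7}$, hence $|K_\alpha\ast\bar f-E_0|\le C\alpha$. With $m(x):=(\alpha+|x|)^{-3}$, we also have
\[|K_\alpha(x)-K_\alpha(y)|\le C(m(x)+m(y))|x-y|,\qquad m\le R^3,\qquad\|m\one_{\mathsf B_1}\|_{q'}\le C\log N.\]
With probability tending to $1$, for all $t\le\tau$ and $|x|\le N$,
\begin{equation}\label{eq:LLN}
|K_\alpha\ast\bar\mu_N-E_0|\le C\alpha,\qquad m\ast\bar\mu_N+m\ast\mu_N\le C\log N.
\end{equation}
Indeed, at fixed $(t,x)$ with $t<\tau$ or $t=0$, the failure probability is $O(N^{-\infty})$, by Hoeffding's inequality and~\eqref{eq:moment}. As all speeds are at most $CR$, a grid of mesh $N^{-1}$ gives the uniform statement.

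Let $\mathcal X:=\{i:A_i(\tau)>C_2\alpha\}$. For $C_2$ large, \eqref{eq:excess} gives $\E\#\mathcal X\le CN^{1-b/3}/\alpha$. Hence $\#\mathcal X\le\alpha^3N$ with probability tending to $1$. Set $\Delta(t):=\max_{i\notin\mathcal X}|X_i-\bar X_i|(t)$. From~\eqref{eq:LLN} and $|K_\alpha|\le C\alpha^{-2}$, we get for $t\le\tau$,
\[\max_i|\beta_i|\le C(\alpha+\Delta\log N),\qquad\max_{i\notin\mathcal X}|V_i-\bar V_i|(t)\le C\alpha+C\log N\int_0^t\Delta.\]
Thus $\Delta(t)\le C\alpha+C\log N\int_0^t(t-s)\Delta(s)\,ds$, which yields $\Delta\le C\alpha e^{C\sqrt{\log N}}$. It follows that $\max_i|\beta_i(\tau)|<\alpha^{3/4}$, so $\tau=T$ with probability tending to $1$. On this event, $\sup_{[0,T]}\dBL(\mu_N,\bar\mu_N)\to0$.

Finally, $\bar Z_i$ stays within $C\sqrt\alpha\sup_{[0,T]}|B_i|$ of the Vlasov characteristic issued from $Z_i(0)$. Since the characteristic flow is Lipschitz, the law of large numbers at time $0$ concludes the proof.
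\end{proof}

\section{Failure below the threshold}\label{sec:sharp}
In this section, we keep the notation of Section~\ref{sec:hier} only up to~\eqref{eq:ODE}. We take $d\ge3$, so that
\[\gamma_*:=\frac{3d-1}{d+1}\le\frac{d+1}2.\]

\subsection{A stable two-body collapse}
\begin{lemma}\label{lem:algebra}
Let $\Pi$ be a real monic polynomial of degree $2d$ with no term of degree $2d-1$. Then $\Pi(s)=\det(s^2-2sJ+S)$ for some real $d\times d$ matrices $J,S$, with $J$ antisymmetric of rank $2$.
\end{lemma}

\begin{proof}
Let $\Pi_0(s):=\prod_{j=1}^{d-1}(s^2-j)$, and expand $\Pi/\Pi_0=s^2+a_0+\sum_j\frac{a_j+b_js}{s^2-j}$. By the Schur complement formula,
\[\frac1{\Pi_0(s)}\det\begin{pmatrix}s^2+a&(x_j+\omega s)_j\\(y_j-\omega s)_j&\operatorname{diag}(s^2-j)\end{pmatrix}
=s^2+a+(d-1)\omega^2+\sum_{j=1}^{d-1}\frac{\omega^2j-x_jy_j+\omega(x_j-y_j)s}{s^2-j}.\]
For large $\omega$, the equations $x_j-y_j=b_j/\omega$ and $x_jy_j=\omega^2j-a_j>0$ have real solutions. It remains to take $a:=a_0-(d-1)\omega^2$.
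\end{proof}

\begin{lemma}\label{lem:funnel}
Let $\gamma>\gamma_*$. There exist an odd field $F_*\in C^\infty(\R^d\setminus\{0\};\R^d)$, a unit vector $\mathsf e$, an open cone $\Cc$, a closed ball $\Uc\subset\R^{2d}$, and $\varrho,\delta\in(0,\frac14)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item $F_*(\varrho y)=\varrho^{-\gamma}F_*(y)$, and $F_*=0$ on $\Cc$.
\item If $(y,u)\in\Uc$, then $|u+\mathsf e|\le\frac14$, and $y-s(u+w)\in\Cc$ for all $s\ge0$ and $|w|\le\delta$.
\item Let $w(t)$ be continuous with $|w|\le\delta$. Every solution of
\begin{equation}\label{eq:two}
\dot y=u+w(t),\qquad\dot u=F_*(y)
\end{equation}
starting within distance $\delta$ of $\Uc$ stays in $\{|y|\le C\}$ and reaches $y=0$ in time at most $C$. For small $|y|$, it satisfies $|u|\ge c|y|^{(1-\gamma)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: An attracting spiral.}
Set $\nu:=\frac2{\gamma+1}$ and $\mu:=\frac{d+1-2d\nu}{2d-1}$. The condition $\gamma>\gamma_*$ means that $\mu>0$. In the variable $s=\lambda-\nu+\frac12$, the polynomial $(\lambda-1)(\lambda+\mu)^{2d-1}$ has no term of degree $2d-1$. Take $J,S$ from Lemma~\ref{lem:algebra}, and set $Q:=\nu+J$ and $M:=J^2-\frac14-S$. Then
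\begin{equation}\label{eq:char}
\det\big((\lambda+1-Q)(\lambda-Q)-M\big)=(\lambda-1)(\lambda+\mu)^{2d-1}.
\end{equation}
Since $\lambda=1$ is a root and $Q$ is invertible, there is a unit vector $y_0$ with $MQy_0=(Q-2)(Q-1)Qy_0$.

On the unit sphere, choose a smooth odd field $F$, supported in small caps around $\pm y_0$, such that $F(y_0)=(Q-1)Qy_0$ and the tangential derivative at $y_0$ is the restriction of $M$. Extend it by
\[F(e^{\sigma Q}y)=e^{\sigma(Q-2)}F(y),\qquad\sigma\in\R.\]
This is well defined, as $|e^{\sigma Q}y|=e^{\nu\sigma}|y|$. Differentiating in $\sigma$ and using the choice of $y_0$, we find $DF(y_0)=M$.

Consider~\eqref{eq:two} with $F$ in place of $F_*$. Write $y=e^{\sigma Q}\eta$ and $u=e^{\sigma(Q-1)}\zeta$ with $|\eta|=1$, and let a prime denote $e^\sigma\frac d{dt}$. Then
\[\eta'=\zeta+\tilde w-\sigma'Q\eta,\qquad\zeta'=F(\eta)-\sigma'(Q-1)\zeta,\qquad\sigma'=\tfrac1\nu\,\eta\cdot(\zeta+\tilde w),\]
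where $|\tilde w|=e^{(1-\nu)\sigma}|w|\le|w|$ for $\sigma\le0$. For $w=0$, the point $(\eta,\zeta)=(y_0,-Qy_0)$ is an equilibrium, with $\sigma'=-1$. Set
\[\mathcal M:=\begin{pmatrix}Q&1\\M&Q-1\end{pmatrix},\qquad\mathsf v:=\begin{pmatrix}Qy_0\\-(Q-1)Qy_0\end{pmatrix}.\]
We have $\mathcal M\mathsf v=\mathsf v$, and $\mathsf v$ is transversal to $\{|\eta|=1\}$. The linearization at the equilibrium is $\mathcal M$ followed by the projection along $\mathsf v$. Since~\eqref{eq:char} is the characteristic polynomial of $\mathcal M$, all eigenvalues of the linearization equal $-\mu$.

A quadratic Lyapunov function now provides arbitrarily small neighborhoods of the equilibrium that are forward invariant for $\sigma\le0$, provided $|w|$ is small enough. In them, $\sigma'\le-\frac12$. Hence $y$ reaches $0$ in bounded time, with $|u|\asymp|y|^{(\nu-1)/\nu}=|y|^{(1-\gamma)/2}$.

\medskip\noindent\emph{Step 2: An entrance from infinity.}
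As $J$ has rank $2$, the directions $\pm e^{\sigma J}y_0$ lie on at most two circles. Since $d\ge3$, for small caps $F$ vanishes on a cone around some line $\R\mathsf e$. Let $\mathcal S$ be the union of this line and the two spirals $\pm\{e^{\sigma Q}y_0:\sigma\in\R\}$.

Choose a solution $y_1(t)$, $t\ge0$, of $\ddot y=F(y)$ that starts close to the equilibrium, with $|y_1(0)|=1$ and $y_1(0)\notin\mathcal S$. Continue it as a solution for a short negative time. Then extend it to all $t<0$ as a smooth curve avoiding $\mathcal S$, with $\frac d{dt}|y_1|<0$, and with $y_1(t)=y_*-t\mathsf e$ for large $-t$, where $0\ne y_*\perp\mathsf e$. This is possible because $\mathcal S$ meets each sphere in four points, whose complement is connected.

The extension is embedded and disjoint from its negative, and $\ddot y_1-F(y_1)$ has compact support in $t<0$. Hence there is a smooth odd field $F_1$, compactly supported in $\{|y|>1\}\setminus\mathcal S$, such that $\ddot y_1=(F+F_1)(y_1)$. Choose $\sigma_0$ large with $e^{\sigma_0J}=1$, and set
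\[\varrho:=e^{-\nu\sigma_0},\qquad F_*(y):=F(y)+\sum_{n\in\mathbb Z}\varrho^{-\gamma n}F_1(\varrho^{-n}y).\]
All terms of the sum vanish on a narrower cone $\Cc$ around $\R\mathsf e$. They also vanish when $\eta$ lies in a fixed neighborhood of $y_0$. Neither set depends on $\sigma_0$. This proves~(i). It also shows that, for large $\sigma_0$, the terms with $n\ne0$ vanish along $y_1$, so that $\ddot y_1=F_*(y_1)$.

Let $\Uc$ be a small ball around $(y_*+L\mathsf e,-\mathsf e)$ with $L$ large. Then~(ii) holds for small $\delta$. Property~(iii) follows from continuous dependence on a finite time interval, followed by Step~1.
\end{proof}

\subsection{Collapse in the particle system}
Let $\frac{d+1}2<\gamma\le\frac d2+1$ and $0<\varsigma\le1$, and note that $2<\gamma<d$. We take
\[K:=\tfrac\varsigma2\chi F_*,\qquad K_\ell:=(1-\chi(3x/\ell))K,\qquad r:=\varrho^n,\qquad N:=\lceil\varsigma r^{1-\gamma}\rceil,\qquad n\uparrow\infty.\]
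Fix $f_\circ$ with $\sqrt{f_\circ}\in C_c^\infty$, positive on $\{|z|\le10\}$. We study~\eqref{eq:SDE} with kernel $K_\ell$ and initial law $f_\circ^{\otimes N}$. All probability estimates are uniform in small $\ell$. By Lemma~\ref{lem:absorb}, it suffices to show that, with probability at least $c>0$, some speed exceeds $\ell^{-1/4}$ before a time that tends to $0$ with $1/N$.

Given $\delta_1>0$, call the pair $(i,j)$ \emph{isolated} if
\[\sum_{m:\,m\ne l,\ \{l,m\}\ne\{i,j\}}\Big(\frac r{|X_{lm}|}\Big)^\gamma\le\delta_1\qquad\text{for every $l$}.\]
Given $C_3$, call it \emph{ready} if in addition $(X_{ij}/r,V_{ij})\in\Uc$ and $\max_l|Z_l|\le C_3$.

\begin{lemma}\label{lem:ready}
Let $\delta_1$ be small enough, depending only on $C_3$ and $F_*$. If a pair is ready at a stopping time, then with conditional probability $1-o(1)$ some speed exceeds $\ell^{-1/4}$ within time $Cr$, for $\ell$ small enough depending on $N$.
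\end{lemma}

\begin{proof}
With probability $1-o(1)$, all noise increments over time $Cr$ are at most $\delta_1$. All distances other than $|X_{ij}|$ are initially at least $r\delta_1^{-1/\gamma}$. Until one of them halves, the total force on each particle, apart from the force within the pair, is at most $C\delta_1/r$. Over time $Cr$, it contributes an impulse $O(\delta_1)$.

Let $\lambda_N^2:=\varsigma r^{1-\gamma}/(N-1)$, so that $\lambda_N\to1$. In the time variable $\lambda_Nt/r$, the function $y:=X_{ij}/r$ then solves~\eqref{eq:two} with $w=O(\delta_1)$, as long as $|X_{ij}|\ge\ell$. By Lemma~\ref{lem:funnel}(iii), $y$ remains bounded. The center of mass of the pair and all other particles move by $O(r)$. So for small $\delta_1$, no other distance halves. Hence $|X_{ij}|$ reaches $\ell$, with relative speed at least $c(\ell/r)^{(1-\gamma)/2}-1>2\ell^{-1/4}$.
\end{proof}

We next estimate the cost of isolation. Consider an exchangeable law of mass at most one, supported in $\{\max_l|z_l|\le C_3\}$. Suppose that, for each fixed $n$ and the nonnegative functions $g$ used below,
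\begin{equation}\label{eq:flat}
\E\,g(Z_1,\ldots,Z_n)\le C_n\int_{\max_l|z_l|\le C_3}g.
\end{equation}
Then, for $\varphi\ge0$ on $\D^2$,
\begin{equation}\label{eq:crowd}
\E\big[\varphi(Z_1,Z_2)\one_{(1,2)\text{ not isolated}}\big]\le C(N^2r^d+r)\int\varphi.
\end{equation}
To see this, let $k:=\lceil\gamma\rceil$, and choose $L$ with $(k+2)L^{-\gamma}\le\delta_1/2$. The event that another pair is within distance $Lr$ gives the first term. Outside this event, all terms in the definition of isolation are at most $L^{-\gamma}$. If isolation fails at $l$, the first inequality in~\eqref{eq:factorial} gives
\[\sum_{m_1,\ldots,m_k\notin\{1,2,l\}\text{ distinct}}\ \prod_{s=1}^k\Big(\frac r{|X_{lm_s}|}\Big)^\gamma\ge\Big(\frac{\delta_1}2\Big)^k.\]
Summing over $l$, this contributes at most $CN(Nr^\gamma)^k\int\varphi\le Cr\int\varphi$.

\begin{proof}[Proof of Theorem~\ref{th:sharp} for $\alpha=0$]
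Take $\gamma=\frac d2+1$, so that $K\in L^p$ and $N^2r^d\to\varsigma^2$. At time $0$, \eqref{eq:flat} holds for all $g$. By~\eqref{eq:crowd}, the pair $(1,2)$ is ready with probability at least $(c-C\varsigma^2-o(1))r^d$. For small $\delta_1$, at most two ordered pairs are ready simultaneously. For small $\varsigma$, some pair is therefore ready with probability at least $c\varsigma^2$. Lemma~\ref{lem:ready} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp} for $\alpha>0$]
Take $\varsigma=1$ and $\frac{d+1}2<\gamma<\min\{\frac dp,\frac d2+1\}$. Then $K\in L^p$ and $N^2r^d\to0$. For a small $c_0>0$, set
\[t_N:=\frac{c_0}{N^2r^{d-1}}\asymp N^{-\kappa},\qquad\kappa:=2-\frac{d-1}{\gamma-1}>0.\]
Constants $c,C$ in Steps~1--3 do not depend on $c_0$. We use~\eqref{eq:split} with $H=K_\ell$ and $E_0=\beta_i=0$.

\medskip\noindent\emph{Step 1: Stopping time.}
Fix smooth nonzero functions $\varphi_0,\varphi_1\ge0$, supported in $\Uc$ and in the unit ball of $\D$. Write $(y,u):=z_1-z_2$, and let $u^\perp$ be the component of $u$ orthogonal to $y$. Set $\psi(y):=(r^2+|y|^2)^{1/2}$. For a constant $C_4$ to be chosen, define
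\[\varphi:=\frac{c_0}r\varphi_0\Big(\frac yr,u\Big)\varphi_1(z_1),\qquad
h_*:=\frac{h(y)}{N-1}\one_{\frac{h(y)}{N-1}>\frac{|u^\perp|^2}{C_4\psi(y)}},\qquad
\Sigma_t:=\sum_{i\ne j}\int_0^t(\varphi+h_*)(Z_i,Z_j).\]
Let $\tau$ be the minimum of $t_N$ and the first time at which
\begin{equation}\label{eq:stop2}
\max_i|B_i|\ge1,\quad\text{or}\quad\max_iA_i\ge32/\kappa,\quad\text{or}\quad\max_{i\ne j}Y_{ij}\ge2,\quad\text{or}\quad\Sigma\ge1.
\end{equation}
Up to time $\tau$, all $|Z_i|$ are bounded by a constant $C_3$ independent of $C_4$. Where $h_*>0$ and $|y|\ge r$, we have $|u^\perp|^2\le C(r/|y|)^{\gamma-1}$. Since $\gamma_*<\gamma<d$, it follows that
\begin{equation}\label{eq:flux}
\int_{|u|\le2C_3}h_*\,dy\,du\le Cr^{d-1}\int_{\R^d}|x|^{-\gamma}\langle x\rangle^{-(\gamma-1)(d-1)/2}dx\le Cr^{d-1}.
\end{equation}

\medskip\noindent\emph{Step 2: Upper bounds.}
Apply Lemma~\ref{lem:dual} with $q=\log N$ and $W_n:=\exp(\lambda\sum_{j>n}Y_{1j})$, where $\lambda:=\frac\kappa8\log N$. Before $\tau$, we have $W_n\le e^{2\lambda}W_{n+1}$. By~\eqref{eq:Holder}, $u_n:=\|G^n[W_n]\|_q^2$ satisfies~\eqref{eq:ODE} on $[0,t_N]$, with $D=1/t_N$ and $D'=C\lambda^2e^{4\lambda}=o(D)$. Hence $\|G_t^n[W_n]\|_q\le C^n$.

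Fix $s\in(1,d/\gamma)$. If $\|g\|_1\le m$ and $\|g\|_s\le N^Cm$, interpolation gives $\|g\|_{q'}\le Cm$, because $q=\log N$. Every function used below or in~\eqref{eq:crowd} has polynomially bounded $L^s$ norm, and the bound $m$ used for its integral is at least a power of $N^{-1}$. So we may use~\eqref{eq:flat}, with these bounds, for the law of $Z(t)$ restricted to $\{t<\tau\}$.

The first three events in~\eqref{eq:stop2} occur at time $\tau$ with probability $O(N^{-3})$. For the first, use $t_N\asymp N^{-\kappa}$. For the second, use
\[\E e^{\lambda A_1(\tau)}\le1+C\lambda e^{2\lambda}t_N\le2.\]
For the third, note that $D^2\psi(u,u)\ge|u^\perp|^2/\psi$. By~\eqref{eq:Morawetz}, outside an event of probability $O(N^{-\infty})$, we have $Y_{ij}(\tau)\le C/C_4+\Sigma_\tau$ for all pairs, with $C$ independent of $C_4$. We fix $C_4:=2C$.

\medskip\noindent\emph{Step 3: Lower bound.}
Let $\phi(t):=\int_0^{t_N-t}P_s^{\otimes2}\varphi\,ds$. The positivity of $f_\circ$ and~\eqref{eq:Kolm} give
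\[\E\phi(0,Z_1(0),Z_2(0))\ge\frac{c\,c_0^2}{N^2},\qquad\|\phi(t)\|_1\le\frac{Cc_0^2}{N^2},\qquad\|\nabla_v\phi(t)\|_1\le C\sqrt{t_N}\,r^{d-1}.\]
Under the free dynamics, the relative velocity oscillates by at most $\delta$ during time $t_N$, except with probability $O(N^{-\infty})$. By Lemma~\ref{lem:funnel}(ii), such a path spends time at most $Cr$ in the support of $\varphi$. Moreover, it can reach that support only from $y\in\Cc$. Hence $\phi\le Cc_0$, and both $\phi$ and $\nabla_v\phi$ are $O(N^{-\infty})$ wherever $h(y)\ne0$.

It\^o's formula for $(1-\Sigma_t)\phi(t,Z_1,Z_2)$ yields
\[\E\int_0^\tau\varphi(Z_1,Z_2)\,dt\ge\E\phi(0)-\E\big[(1-\Sigma_\tau)\phi(\tau)\big]-\E\int_0^\tau\phi\,d\Sigma-\sum_{i=1}^2\E\int_0^\tau|\Fo_i||\nabla_{v_i}\phi|\,dt.\]
We bound the three error terms.
\begin{itemize}
\item The product $(1-\Sigma_\tau)\phi(\tau)$ vanishes if $\tau=t_N$ or $\Sigma_\tau=1$. By Step~2, its mean is $O(N^{-3})$.
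\item In $\int\phi\,d\Sigma$, the pairs other than $\{1,2\}$ contribute at most $Ct_NN^2r^{d-1}\sup_t\|\phi\|_1\le Cc_0^3N^{-2}$, by~\eqref{eq:flat} and~\eqref{eq:flux}. The pair $\{1,2\}$ contributes at most $Cc_0t_N\|\varphi\|_1+O(N^{-\infty})\le Cc_0^3N^{-2}$.
\item In the last term, the mutual force contributes $O(N^{-\infty})$. The other forces contribute at most $Ct_N^{3/2}r^{d-1}=o(N^{-2})$.
\end{itemize}
For small $c_0$, we conclude that $\E\int_0^\tau\varphi(Z_1,Z_2)\,dt\ge c\,c_0^2N^{-2}$.

\medskip\noindent\emph{Step 4: Conclusion.}
By~\eqref{eq:crowd}, the same lower bound holds if we keep only the times at which $(1,2)$ is isolated. The random variable
\[\sum_{i\ne j}\int_0^\tau\varphi(Z_i,Z_j)\one_{(i,j)\text{ isolated}}\,dt\le\Sigma_\tau\le1\]
therefore has mean at least $c\,c_0^2$. With at least this probability, some pair is ready before time $t_N$. We apply Lemma~\ref{lem:ready} at the first such time.
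\end{proof}

\appendix
\section{Weak duality solutions}\label{app}
Following~\cite[Appendix~A]{BDJ}, a \emph{weak duality solution} of~\eqref{eq:Liouville} is a function $F_N\in L^\infty_\loc(\R^+;L^1(\D^N))$, weakly continuous in $L^1_\loc$, with the following property. For all $t>0$ and $\Phi^t\in L^\infty(\D^N)$, the backward Liouville equation has a weakly-* continuous distributional solution $\Phi$ on $(-\infty,t]$ with
\[\Phi(t)=\Phi^t,\qquad\|\Phi\|_\infty\le\|\Phi^t\|_\infty,\qquad\int\Phi^tF_N(t)=\int\Phi(0)F_N^\circ.\]

Let $K$ be as in Theorem~\ref{th:main} or~\ref{th:cons}, and smooth away from the origin. Set $\chi_\ell(x):=(1-\chi(3x/\ell))\chi(\ell x)$. Then $K_\ell:=\chi_\ell K$ satisfies~\eqref{eq:approx}. In the conservative case, so does $K_\ell:=-\nabla(\chi_\ell U)$. Indeed, $\|U\nabla\chi_\ell\|_{L^p(\mathsf B_1)}\le C\|U\|_{L^{p^*}(\mathsf B_\ell)}\to0$, and $U$ grows at most linearly.

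\begin{lemma}\label{lem:compare}
Let $\alpha>0$, and let $K_\ell\in C_b^\infty$ coincide with $K$ for $\ell\le|x|\le1/\ell$. Let $Z$ solve~\eqref{eq:SDE} with kernel $K_\ell$ and data~\eqref{eq:init}, with law $F_{N,\ell}$. Let $\pi_{N,\ell}$ be the probability that $Z$ does not stay in
\[\mathcal K:=\{\max_i|z_i|\le N,\ \min_{i\ne j}|x_i-x_j|\ge2\ell\}\]
during $[0,T]$. For fixed large $N$ and $\ell\downarrow0$, the following hold.
\begin{enumerate}[\rm(i)]
\item $\pi_{N,\ell}\le\Pm[\max_i\sup_{[0,T]}|Z_i|>N]+o(1)$.
\item Every weak duality solution satisfies $\|F_N(t)-F_{N,\ell}(t)\|_1\le2\pi_{N,\ell}$ for $t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
If all speeds are at most $N$, a pair that comes within distance $2\ell$ spends time at least $\ell/(2N)$ within distance $3\ell$. For independent data, the density is bounded by $\|f_\circ\|_\infty^N$. So the event that this happens while $\max_i|Z_i|\le N$ has probability at most $C_N\ell^{d-1}$. By~\eqref{eq:init}, this proves~(i).

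For~(ii), let $|\Phi^t|\le1$, and let $\Phi$ be a dual solution. By H\"ormander's theorem~\cite{Hor}, $\Phi$ is smooth near $\mathcal K$ at times $s<t$. It\^o's formula up to the exit time from $\mathcal K$ gives
\[\Big|\int\Phi(0)F_N^\circ-\int\Phi(s)F_{N,\ell}(s)\Big|\le2\pi_{N,\ell}.\]
Let $s\uparrow t$, using that $F_{N,\ell}$ is continuous in $L^1$, and take the supremum over $\Phi^t$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\alpha\ge0$, let $K_\ell\in C_b^\infty$ converge to $K$ in $L^1_\loc$, and let $F_N^\circ=f_\circ^{\otimes N}$. Let $\tilde F_{N,\ell}(t)$ be the law of $Z(t)$, for the kernel $K_\ell$, restricted to the event $\mathcal E_t$ that no speed has exceeded $\ell^{-1/4}$. Along a subsequence, $\tilde F_{N,\ell}(t)$ converges vaguely for all $t$ to a symmetric nonnegative weak duality solution. Its mass is at most the lower limit of $\Pm[\mathcal E_t]$ along that subsequence.
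\end{lemma}

\begin{proof}
Set $\Phi_\ell(s,z):=\E_z[\Phi^t(Z(t-s))\one_{\mathcal E_{t-s}}]$. Then
\[0\le\tilde F_{N,\ell}\le\|f_\circ\|_\infty^N,\qquad|\Phi_\ell|\le\|\Phi^t\|_\infty,\qquad\int\Phi^t\tilde F_{N,\ell}(t-s)=\int\Phi_\ell(s)F_N^\circ.\]
Moreover, $\Phi_\ell$ solves the regularized backward equation in $\{\max_i|v_i|<\ell^{-1/4}\}$, with final datum $\Phi^t$. Indeed, it is a bounded limit of Feynman-Kac solutions whose killing rates vanish on that set. These sets exhaust $\D^N$. The compactness argument in the proof of~\cite[Proposition~A.2]{BDJ} is local in phase space and uses only these properties, so it applies unchanged. The bound on the mass follows from lower semicontinuity.
\end{proof}

\end{document}
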